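\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\V}{\mathbb V}\newcommand{\EE}{\mathbb E}\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathcal E}\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Regulators of infinite rank]{Flat sections, elliptic curves, and regulators of infinite rank on K3 surfaces over $\Qb$}
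\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By counting algebraic values of flat sections of Gauss--Manin connections, we show that the regulator on indecomposable $K_1$ has image of infinite rank for every $K3$ surface and every abelian surface defined over $\Qb$. In Picard rank at least $19$, and for $H\oplus E_8\oplus E_8$-polarized $K3$ surfaces, this holds already for the transcendental regulator. We prove the same for the Abel--Jacobi map on the product of any $K3$ or abelian surface with any elliptic curve over $\Qb$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about the regulator on $K_1$ of a $K3$ surface defined over a number field, where there is no parameter in which to differentiate. We first bound the number of points at which flat sections of a Gauss--Manin connection take algebraic values (\S2), and recall how regulators give rise to such sections (\S3).

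The second half of the paper shows that a regulator image of finite rank would violate this bound. In Picard rank at most $18$ the excess points come from a family of elliptic curves on the surface (\S4). In higher rank they come from its isogeny class (\S5). We close with the irrationality questions that the method leaves open (\S6). The rest of this introduction states the results and compares them with earlier work.

Fix $\Qb\subset\C$. Varieties and cycles are defined over $\Qb$ unless we say otherwise. Let $X$ be a $K3$ or abelian surface of Picard rank $\ell$, and $T\subset H^2(X,\Q)$ the orthogonal complement of its divisor classes. The cycle class map to Deligne cohomology \cite{KLM} induces the reduced regulator
\[
\underline{\cl}_{2,1}:\CH^2(X,1;\Q)\to\frac{(F^1T_\C)^\vee}{H_2(X,\Q)},
\]
which vanishes on decomposable cycles. Restricting functionals to a subspace $U\subset F^1T_\C$ gives a map $\cl_U$ to $U^\vee/H_2(X,\Q)$. For $U=H^{2,0}(X)$ this is the transcendental regulator $\Phi_{2,1}$ of Chen, Doran, Kerr and Lewis \cite{CDKL}. The \emph{rank} of such a map is the dimension of its image over $\Q$. Here is our main result.

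\begin{thm}\label{main}
For every $K3$ or abelian surface over $\Qb$, the regulator $\underline{\cl}_{2,1}$ has infinite rank.
\end{thm}

It follows from two sharper statements. Note that $\dim F^1T_\C=21-\ell$ for a $K3$ surface.

\begin{thm}\label{low}
Let $X/\Qb$ be a $K3$ surface with $\ell\le18$. Let $U\subset F^1T_\C$ have dimension at least $3$ and be spanned by classes in $H^2_{\rm dR}(X/\Qb)$. Then $\cl_U$ has infinite rank.
\end{thm}

\begin{thm}\label{high}
Let $X/\Qb$ be a $K3$ surface which has $\ell\ge19$ or is polarized by $H\oplus E_8\oplus E_8$. Then $\Phi_{2,1}$ has infinite rank.
\end{thm}

The proof of Theorem \ref{high} also applies to ordinary cycles. For a threefold $Y$ with trivial canonical bundle, write
\[
\Phi_{2,0}:\CH^2_{\hom}(Y;\Q)\to H^{3,0}(Y)^\vee/H_3(Y,\Q)
\]
for the Abel--Jacobi map evaluated on the holomorphic $3$-form.

\begin{thm}\label{three}
Let $X$ be a $K3$ or abelian surface and $E$ an elliptic curve, both over $\Qb$. Then $\Phi_{2,0}$ has infinite rank on $X\times E$.
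\end{thm}

Up to isogeny, this includes the Jacobian of the Fermat quartic.

\medskip
In \cite{CDKL}, $\Phi_{2,1}$ is shown to be non-trivial on very general $K3$ surfaces with $\ell<20$, and the case $\ell=20$ is left as a question. Later work, such as \cite{NS}, bounds ranks from below by applying Picard--Fuchs operators to normal functions. These arguments discard countably many subvarieties of moduli, which might contain every algebraic point. Baldi, Binyamini and Urbanik \cite{BBU} have proved that Hodge generic algebraic points are dense, but this does not reach a prescribed point. The real regulator \cite{CL} can be evaluated at a prescribed point, but independence over $\R$ accounts for at most $20-\ell$ classes.

Over $\Qb$, Chow groups have been shown to have infinite rank by reduction modulo primes \cite{Mi}, or by combining Galois theory with Abel--Jacobi classes of large order \cite{Sc,Li}. Neither approach shows that the Hodge-theoretic invariants have infinite rank. The Bloch--Beilinson conjectures predict that they do, and this is a statement about linear independence of periods. The difficulty is illustrated by the Ceresa cycle of the Fermat quartic. Bloch \cite{Bl} proved that it has infinite order, without deciding whether Harris's invariant \cite{Ha} is irrational. We know of no earlier published example over $\Qb$ in which one of the maps above is shown to have infinite rank.

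A general theorem on relations among periods has just been announced \cite{OAI}. We know it only by citation and make no use of it. Grothendieck's period conjecture would reduce our theorems to the existence of infinitely many independent extensions of motives, which would still have to be proved.

Several of our tools are borrowed. Theorem \ref{SL} is a local relative of the geometric Schneider--Lang theorems of Gasbarri \cite{Ga} and Herblot \cite{He}. Its proof uses Laurent's interpolation determinants \cite{La}, Shidlovsky's Wronskian argument, and a destabilizing subobject as in \cite{FW}. Torsion multisections appear as constant cycle curves in work of Huybrechts and Voisin \cite{Hu}, and translating a normal function by isogenies goes back to Nori \cite{No}. The main new point, in \S4, is to use \emph{many} constant cycle sections at once. With $\rho$ sections one finds about $Q^{\rho+2}$ cycles over fields of degree $O(Q^2)$, while a regulator of finite rank allows only about $Q^{4\rho/5+O(1)}$.

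\section{Algebraic values of flat sections}

\subsection{A counting theorem}

Let $B$ be a smooth geometrically connected curve over a number field $F\subset\C$, and $h$ the logarithmic height for an ample divisor on its completion. Call a connection $\M$ on $B$ \emph{geometric} if it is a subquotient, over $F$, of a sum of Gauss--Manin connections of smooth $B$-schemes and their duals.

For a local flat section $y$, let $\trdeg y$ be the transcendence degree over $\C(B)$ of its coordinates in an algebraic frame. Algebraic relations persist under analytic continuation, so
\begin{equation}\label{orbit}
\trdeg y\ \ge\ \dim\,(\text{Zariski closure of the monodromy orbit of }y).
\end{equation}

\begin{thm}\label{SL}
Let $\M$ be geometric. All but finitely many points of $B(\C)$ lie in a disk $\Delta$ with the following property. Let $z_1,\dots,z_e$ be flat sections on $\Delta$, and let $c,D,H\ge1$. Let $t_1,\dots,t_N\in\Delta$ be distinct algebraic points with $[F(t_i):F]\le D$ and $h(t_i)\le H$. Let $y_1,\dots,y_N$ be complex linear combinations of the $z_j$ with $\trdeg y_i\ge c$.
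\begin{enumerate}
\item[(a)] If each $y_i(t_i)$ lies in a subspace of dimension $\le k$ defined over $F(t_i)$, and $c>e+2k$, then
\[
N\ll DH\,(D^2H)^{(e+k+1)/(c-e-2k)}.
\]
\item[(b)] If each $y_i$ is a rational combination of the $z_j$, and each vector $y_i(t_i)$ is defined over $F(t_i)$, then
\[
N\ll DH\,(D^2H)^{(e+1)/c}.
\]
\end{enumerate}
The implied constants depend only on $\M,\Delta,h,e,k,c$.
\end{thm}

No bound is assumed on the heights of the subspaces or of the rational coefficients. This is essential, since we will have no control over them.

We start by passing to the affine line. Regard $B$ as a $\Q$-scheme. After shrinking it, there is a finite \'etale map $x$ onto an open subset of $\mathbb A^1_\Q$ such that $x_*\M^\vee$ is free, say of rank $\nu$. Pairing with a basis turns flat sections into solutions of a system
\begin{equation}\label{system}
y'=Ay,\qquad A\in M_\nu(\Q(x)).
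\end{equation}
This preserves transcendence degrees and rationality over $F(t)$. Also $h(x(t))\ll h(t)+1$.

At a regular algebraic point $\alpha$, let $Y_\alpha$ be the fundamental matrix with $Y_\alpha(\alpha)=1$. We say that \eqref{system} has \emph{size $\le\sigma$ at $\alpha$} if the Taylor coefficients of $Y_\alpha$ of order $\le n$, taken together as a point of affine space, have absolute logarithmic height $\le\sigma n+o(n)$.

Geometric systems satisfy Galochkin's condition \cite[Ch.~IV, and Appendix to Ch.~V]{A1}. That is, write $y^{(j)}=A_jy$ and choose $q\in\Z[x]$ with $qA$ integral. Then the polynomial matrices $q^jA_j/j!$ with $j\le n$ have a common denominator $\le C^n$. Their degrees are $O(n)$ and their coefficients are $e^{O(n)}$, by the recursion for $A_j$. Hence the size at $\alpha$ is $\ll h(\alpha)+1$ whenever $q(\alpha)\ne0$.

\subsection{An interpolation determinant}

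In this subsection, a subconnection is a $\Q(x)$-subspace of $\Q(x)^\nu$ stable under $d/dx-A$.

\begin{lemma}\label{linear}
Let \eqref{system} be regular on the disk $|x-x_0|\le\varrho$, and let $\sigma,H\ge1$. Let $x_1,\dots,x_N$ be distinct algebraic numbers of height $\le H$ with $|x_i-x_0|\le\varrho/4$, at which the size is $\le\sigma$. Let $y_1,\dots,y_N$ be solutions on the disk such that:
\begin{enumerate}
\item[(i)] they span a complex vector space of dimension $\le g$;
\item[(ii)] $y_i(x_i)$ lies in a subspace $V_i$ of dimension $\le f$, defined over a number field $K_i\ni x_i$ of degree $\le D$;
\item[(iii)] a subconnection containing at least half of them has rank $\ge w>0$.
\end{enumerate}
Then, with a constant depending only on $x_0$ and $\varrho$,
\[
\frac Ng\ \ll\ Df\Big(\sigma+\frac{NDfH}{w}\Big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a quotient system.} Let $S$ be the set of conjugates of the $x_i$. For $\alpha\in S$, let $V_\alpha$ be the sum of the spaces $\iota V_i$, over all $i$ and all embeddings $\iota$ of $K_i$ with $\iota x_i=\alpha$. These spaces are permuted by Galois, and $\sum\dim V_\alpha\le NDf$.

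Put $\theta=2NDf/w$, and choose a subconnection $\N$ maximizing
\[
\sum_{\alpha\in S}\dim(\N_\alpha\cap V_\alpha)-\theta\rk\N .
\]
The maximum is non-negative, so $\rk\N\le w/2$. By (iii), the number $N_0$ of indices with $y_i$ outside $\N$ exceeds $N/2$.

Choose a matrix $p$ over $\Z[x]$ with kernel $\N$ whose rows are independent at every point of $\C$. A bar will denote the image under $p$. The quotient system $\bar y'=\bar A\bar y$ is regular on $S$. By maximality, each of its subconnections $\N'$ satisfies
\begin{equation}\label{stable}
\sum_{\alpha\in S}\dim(\N'_\alpha\cap\bar V_\alpha)\le\theta\rk\N'.
\end{equation}

\emph{Step 2: a matrix with independent rows.} Choose bases of the $\bar V_\alpha$ that are permuted by Galois. For a basis vector $v$, let $\bar y_{\alpha,v}$ be the solution with value $v$ at $\alpha$. We let an integer $n$ tend to infinity. The symbols $O$ and $o$ may depend on all data other than $n$, whereas $C$ and $\ll$ depend only on the disk.

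Form a matrix with one row for each $(\alpha,v,j)$, $0\le j<n$. This row lists the $j$th Taylor coefficients at $\alpha$ of the vectors $x^a\bar y_{\alpha,v}$, for $0\le a<M$. We claim that the rows are independent for some $M=\theta n+O(1)$.

If there is a relation, there is a Galois equivariant one, with coefficients $c_{\alpha vj}$. Let $u$ be the sum over $\alpha$ of the principal parts of
\[
\sum_{v,j}c_{\alpha vj}(x-\alpha)^{-j-1}\bar y_{\alpha,v}.
\]
It is a non-zero vector over $\Q(x)$. The relation says that the finite residues of $x^au$ sum to zero for $a<M$. So $u$ vanishes to order $>M$ at infinity.

Put $\nabla=d/dx-\bar A$, and let $\N'$ be the subconnection generated by $u$, of rank $b$. Then
\[
\Omega=u\wedge\nabla u\wedge\dots\wedge\nabla^{b-1}u\ne0 .
\]
It vanishes to order $\ge bM-O(1)$ at infinity, and has $O(1)$ finite poles outside $S$, counted with multiplicity. At $\alpha\in S$, the Laurent series $\bar Y_\alpha^{-1}u$ has its coefficients in $\N'_\alpha$ and its polar coefficients in $\bar V_\alpha$. So $\Omega$ has a pole of order at most $(n+\nu)\dim(\N'_\alpha\cap\bar V_\alpha)$ there. Counting zeros and poles and using \eqref{stable}, we get $M\le\theta n+O(1)$. This proves the claim.

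\emph{Step 3: a lower bound.} Let $\delta$ be a non-zero maximal minor. Galois permutes the rows, so $\delta^2\in\Q$. There are at most $NDfn$ rows, each of affine height $\le\sigma n+2HM+o(n)$. Let $\Sigma$ be the sum of $\log^+$ of their maximum norms. Both $|\delta|$ and $\Sigma$ are the same at all archimedean places. At a finite place, $\delta$ is bounded by the product of the row norms. The product formula therefore gives
\begin{equation}\label{lower}
\log|\delta|\ \ge\ \Sigma-NDfn(\sigma n+2HM)-o(n^2).
\end{equation}

\emph{Step 4: an upper bound.} For each of the $N_0$ indices with $\bar y_i\ne0$, exchange a suitable basis vector of $\bar V_{x_i}$ for $\bar y_i(x_i)$. This multiplies $|\delta|$ by $e^{O(n)}$, and produces $J=N_0n$ rows made of Taylor coefficients of the $x^a\bar y_i$.

Let $\zeta_1,\dots,\zeta_g$ be solutions spanning the $y_i$. Let $\mathbf b_{\kappa l}$ be the row of $l$th Taylor coefficients at $x_0$ of the $x^a\bar\zeta_\kappa$. The new row indexed by $(i,j)$ has the form
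\[
\sum_{\kappa\le g,\ l\ge j}c_{i\kappa}\binom lj(x_i-x_0)^{l-j}\,\mathbf b_{\kappa l}.
\]
By Cauchy's estimate, the term $(\kappa,l)$ has norm $O(C^{M+n}2^{-l})$.

Expand the determinant multilinearly in these $J$ rows. Only terms with $J$ distinct pairs $(\kappa,l)$ survive, and for these $\sum l\ge J^2/2g-J/2$. Write $2^{-l}=2^{-l/2}\cdot2^{-l/2}$ and use the second factor to sum the series. This gives
\begin{equation}\label{upper}
\log|\delta|\ \le\ \Sigma+CJ(M+n)-\frac{\log2}{4g}J^2+O(n\log n).
\end{equation}
Compare \eqref{lower} with \eqref{upper}, divide by $n^2$, and let $n\to\infty$. We obtain
\[
N_0^2/g\ll N_0(\theta+1)+NDf(\sigma+\theta H),
\]
and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{SL}}

Take $\Delta$ to be a sheet over $|x-x_0|<\varrho/4$, where $q$ has no zero on $|x-x_0|\le\varrho$. For a solution $y$, let $y^{[L]}$ be the vector of all monomials of degree $\le L$ in its coordinates. These vectors solve a system over $\Q(x)$, regular on the same disk. Its fundamental matrix has entries of degree $\le L$ in those of $Y_\alpha$, so its size at each $x(t_i)$ is $\ll LH$.

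\medskip
(a) Apply Lemma \ref{linear} to the $y_i^{[L]}$, with $g=(L+1)^e$ and $f=(L+1)^k$. The coordinates of each $y_i^{[L]}$ span a $\Q(x)$-space of dimension $\ge L^c/c!$, so we may take $w=L^c/c!$. Thus
\[
N\ll L^{e+k}DH\,(L+NDL^{k-c}).
\]
Let $L$ be a large constant multiple of $(D^2H)^{1/(c-e-2k)}$. The second term then contributes at most $N/2$, and (a) follows.

\medskip
(b) Passing to a positive proportion of the indices, we may assume that the same $c$ coordinates of every $y_i$ are algebraically independent over $\C(x)$. Write $y_i=\sum_j\lambda_{ij}z_j$ with $\lambda_i\in\Q^e$. For a set $I$ of indices, let $\chi_I(L)$ be the dimension of the space of functions on $I$ given by polynomials of degree $\le L$ in $\lambda_i$. For even $L$,
\begin{equation}\label{hilb}
\chi_I(L)\le(L+1)^e,\qquad\chi_I(L)\le2^e\chi_I(L/2).
\end{equation}
To see the second inequality, take the standard monomials for a monomial order refining the degree. They are closed under division, and halving exponents with rounding down is at most $2^e$-to-one.

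Choose a non-empty $I$ maximizing $\mu=|I|/\chi_I(L)$. Then $N\le\mu(L+1)^e$. Adjoin $e$ constant coordinates to the system, and apply Lemma \ref{linear} to the solutions $(y_i,\lambda_i)^{[L]}$, $i\in I$. Here $f=1$. These solutions are the values at $\lambda_i$ of one vector-valued polynomial of degree $\le L$, so we may take $g=\chi_I(L)$.

Let $I'\subset I$ contain at least half of $I$. By maximality $\chi_{I'}(L)\ge g/2$, so $\chi_{I'}(L/2)\gg g$ by \eqref{hilb}. Choose this many monomials in $\lambda$ of degree $\le L/2$ that are independent on $I'$. Multiply them by all monomials of degree $\le L/2$ in the $c$ chosen coordinates. No non-trivial $\Q(x)$-combination of the products vanishes at all $(y_i,\lambda_i)$ with $i\in I'$. So (iii) holds with $w\gg L^cg$, and the lemma gives
\[
\mu\ll DH\,(L+\mu DL^{-c}).
\]
Let $L$ be a large constant multiple of $(D^2H)^{1/c}$. Then $\mu\ll DHL$, and (b) follows. \qed

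\section{Intermezzo: regulators as extension classes}\label{ext}

Let $Y$ be smooth and projective of dimension $d\in\{2,3\}$ over a number field $K$. Let $\xi\in\CH^2_{\hom}(Y,3-d)$ be represented by a cycle over $K$, supported on a curve $C$. Consider the exact sequence
\begin{equation}\label{loc}
H^d_C(Y)(2)\to H^d(Y)(2)\to H^d(Y\setminus C)(2)\to H^{d+1}_C(Y)(2)\to H^{d+1}(Y)(2).
\end{equation}
The cycle has a class $[\xi]$ in the fourth term, which maps to zero in the fifth. For $d=3$ it is the fundamental class. For $d=2$, duality turns \eqref{loc} into the homology sequence of the pair $(Y,C)$. In that case $H_1(C)$ injects into $H^1(C^\circ)(1)$ for any smooth dense open $C^\circ\subset C$, and $\xi=\sum(C_i,g_i)$ has class $(d\log g_i)$.

In both cases $[\xi]$ is rational in Betti cohomology. In de Rham cohomology it lies in $F^0$ and is defined over $K$. So it has a rational Betti lift $\xi_B$ to the middle term, and by strictness a lift $\xi_F\in F^0$ defined over $K$. Up to sign and the image of $H^d_C(Y)$, the regulator of $\xi$ is represented by
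\begin{equation}\label{reg}
\xi_F-\xi_B
\end{equation}
(see \cite[\S9]{Ja} and \cite{KLM}). That image is zero for $d=3$ and is spanned by divisor classes for $d=2$, so it does not affect our maps.

Suppose $(Y,C,\xi)$ varies over a curve. After shrinking the curve, \eqref{loc} is a sequence of admissible variations of mixed Hodge structure. The underlying connections are geometric, their Hodge bundles are algebraic, and both commute with specialization.

Regulators are compatible with correspondences. If two $K3$ or abelian surfaces are related by a dominant rational map, its graph and the transpose induce isomorphisms between their spaces $T$. Hence $\underline{\cl}_{2,1}$ has the same rank on both. So do $\Phi_{2,1}$ and, after taking the product with an elliptic curve, $\Phi_{2,0}$. In particular, an abelian surface may be replaced by its Kummer surface, and Theorem \ref{main} follows from Theorems \ref{low} and \ref{high}.

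Finally we recall Manin's theorem of the kernel \cite{Ma,A2}. A section $P$ of a non-isotrivial elliptic scheme over a curve is torsion if its logarithm is a $\C$-linear combination of the periods. It is also torsion if the extension of local systems $H_1(E_t,\{0,P\};\C)$ splits.

\section{Proof of Theorem \ref{low}}

\subsection{Constant cycle sections}

Let $X$ be any $K3$ surface over $\Qb$. By Chen and Gounelas \cite[Theorem A]{CG}, it contains curves of geometric genus one and arbitrarily large self-intersection whose normalizations move with varying moduli. We thus have two non-isotrivial elliptic schemes $\E\to B$ and $\E'\to B'$ over affine curves, with dominant morphisms $f,f'$ to $X$. These map fibers birationally onto their images, and the images in the two families have different self-intersections. We will freely shrink the bases and pass to finite covers. Note that
\begin{equation}\label{inj}
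f^*:T_\C\to H^2(\E,\C)\quad\text{is injective.}
\end{equation}
Indeed, a class in the kernel becomes a combination of curve classes on a compactification of $\E$ mapping to $X$. Pushing forward shows that it is a combination of curve classes on $X$.

There is an ample divisor on $X$ with rational components \cite{MM}. It is connected, so its points have one class $o$ in $\CH_0$, over any algebraically closed extension field. We choose the zero sections of $\E$ and $\E'$ to map into this divisor. Let $k$ be an algebraic closure of $\Qb(B)$, and let $\mathcal P$ be the kernel of the homomorphism
\[
\E(k)\to\CH_0(X_k)\otimes\Q,\qquad P\mapsto f(P)-o .
\]

\begin{prop}\label{sections}
The group $\mathcal P$ has infinite rank.
\end{prop}

\begin{proof}
Suppose that $P_1,\dots,P_\rho$ span $\mathcal P\otimes\Q$. We may assume they are sections over $B$. Let $\Omega\subset X(\C)$ be a small ball about a general point, and choose local inverses of $f$ and $f'$ on it. They give coordinates $(t,z)$ and $(t',z')$, where $t,t'$ are coordinates on the bases and $z,z'$ are elliptic logarithms. By generality:
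\begin{itemize}
\item $dt\wedge dt'$ has no zero on $\Omega$;
\item neither has the Wronskian of the periods $\omega_1',\omega_2'$ of $\E'$;
\item the periods of $\E$ and the logarithms of the $P_j$ span the solution space of a monic differential operator $\mathcal D$ in $t$, holomorphic on a disk containing $t(\Omega)$.
\end{itemize}

For $a\in\C^2$, let $\Gamma_a\subset\Omega$ be the curve $z'=a_1\omega_1'+a_2\omega_2'$. Exactly one $\Gamma_a$ passes through each point in each direction with $dt'\ne0$. So
\[
J=\{(a,y):y\in\Gamma_a\}\cong\Omega\times\C
\]
is a connected manifold, with coordinates $(a,t')$. Regard $z$ as a function of $t$ along $\Gamma_a$. Then $\mathcal Dz$ is a meromorphic function on $J$, with poles only where $\Gamma_a$ is tangent to a level curve of $t$.

If $a\in\Q^2$, then $\Gamma_a$ lies in the image of a torsion multisection of $\E'$. Wherever it is a graph over $t$, it is therefore a branch of an element of $\mathcal P$, and $\mathcal Dz=0$ there. Now $J$ contains points with $a$ real, since the periods are an $\R$-basis of $\C$. It follows that $\mathcal Dz$ vanishes identically.

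Choose a level curve of $t$ that shares no component with the image of any torsion multisection of $\E'$. Let $\Gamma_a$ be tangent to it at some point. By Manin's theorem, $t$ is not constant on $\Gamma_a$ near that point. Hence a piece of $\Gamma_a$ is the graph of a solution of $\mathcal D$. By analytic continuation, so is the germ of $\Gamma_a$ at the point of tangency. But such a graph is transverse to the level curves of $t$, a contradiction.
\end{proof}

\subsection{The cycles}

Fix $\rho$ and independent elements $P_1,\dots,P_\rho\in\mathcal P$. Replace them by multiples, and $B$ by a dense open subset of a cover. We may then assume that $\E$ is in Legendre form, that $0,P_1,\dots,P_\rho$ are disjoint sections, and that there are families of curves with functions
\[
\zeta_j=\sum_i(C_{ji},g_{ji}),\qquad\dv\zeta_j=f(P_j)-f(0).
\]
Let $C_t\subset X$ be the union of $f(E_t)$ and all the $C_{ji,t}$. Let $F$ be a number field over which these data and $U$ are defined.

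Consider the local system
\[
\LL_t=H_1(E_t,\{0,P_1,\dots,P_\rho\};\Z),
\]
of rank $\rho+2$. For a flat section $\gamma$, write $\partial\gamma=\sum n_j\big((P_j)-(0)\big)$. Put $P_\gamma=\sum n_jP_j$, and let $u_\gamma(t)$ be the integral over $\gamma$ of the Legendre differential. Let $[\zeta_j]$ be the chain $\sum_ig_{ji}^{-1}[\infty,0]$, whose boundary is $\dv\zeta_j$. Then
\[
\pi(\gamma)=f_*\gamma-\sum n_j[\zeta_j]
\]
defines a morphism of local systems $\pi:\LL\to H_1(C_t)$, injective on $H_1(E_t)$.

Suppose that $u_\gamma(t)=0$ and $\partial\gamma\ne0$. Then $P_\gamma(t)=0$, so $t$ is algebraic. By Abel's theorem there is a function $g$ on $E_t$, defined over $F(t)$, with divisor $\partial\gamma$. The class of $g^{-1}[\infty,0]$ is $\gamma$, because the difference is a cycle with period zero. Thus
\begin{equation}\label{cycle}
\xi_{\gamma,t}=(f(E_t),g)-\sum n_j\zeta_{j,t}\ \in\CH^2(X,1)
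\end{equation}
is defined over $F(t)$ and has class $[\xi_{\gamma,t}]=\pi(\gamma)$.

\subsection{Monodromy}

The annihilator $U^\perp\subset H_2(X,\C)$ contains the curve classes and $F^0$. Let $\M_t$ be the quotient of $H_2(X,C_t;\C)$ by the image of $U^\perp$. By \S\ref{ext} this is a geometric connection over $F$, with an exact sequence
\[
0\to U^\vee\to\M_t\to H_1(C_t,\C)\to0 .
\]

\begin{lemma}\label{mono}
If $\partial\gamma\ne0$, every flat lift $y\in\M$ of $\pi(\gamma)$ has $\trdeg y\ge\dim U+2$.
\end{lemma}

\begin{proof}
Write $V=H_1(E_t,\C)$, and let $\N\subset\M$ be its preimage. The section $P_\gamma$ is not torsion, so the extension $\C\gamma+V$ does not split. In particular $\pi$ is injective on it. So $\C y+\N$ is a local system with graded pieces $U^\vee$, $V$ and $\C$.

Its algebraic monodromy group acts trivially on the outer pieces, and maps onto $SL(V)$ with unipotent kernel. A Levi subgroup splits the filtration. The Lie algebra $\mathfrak u$ of the kernel is then an $SL(V)$-submodule of
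\[
\Hom(\C,V)\oplus\Hom(V,U^\vee)\oplus\Hom(\C,U^\vee)=\big(V\otimes(\C\oplus U^\vee)\big)\oplus U^\vee .
\]
Hence $\mathfrak u=(V\otimes W)\oplus Z$, with $W\subset\C\oplus U^\vee$ and $Z\subset U^\vee$. The non-splitting above says that $W$ maps onto $\C$.

We claim that $W$ also maps onto $U^\vee$. Otherwise some non-zero $\eta\in U$ extends to a monodromy invariant functional on $\N$. This gives an invariant class in $H^2$ of the mapping cone of $E_t\to X$. Since $B$ is an affine curve, that class comes from $H^2$ of the cone of $\E\to X\times B$. Its image in $H^2(X\times B)=H^2(X)$ is $\eta$. So $f^*\eta=0$, contradicting \eqref{inj}.

The bracket of $v\otimes(a,\alpha)$ and $v'\otimes(a',\alpha')$ is
\[
\langle v,v'\rangle\,(a'\alpha+a\alpha')\in Z .
\]
Take $(1,\alpha_0)\in W$. Then $Z$ contains $2\alpha_0$, and also $\alpha+a\alpha_0$ for all $(a,\alpha)\in W$. Therefore $Z=U^\vee$, and $\mathfrak u\,y=\N$. Now apply \eqref{orbit}.
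\end{proof}

\subsection{The count}

Suppose that $\cl_U$ has finite rank. The preimage $\Lambda\subset U^\vee$ of its image is then a $\Q$-vector space of finite dimension $s$, and $s$ does not depend on $\rho$.

We use two theorems about independent sections of the Legendre family over a cover. By Silverman \cite[Theorem C]{Si}, the points $t$ at which the $P_j(t)$ are dependent have bounded height. By Barroero and Capuano \cite{BC}, there are only finitely many $t$ at which they satisfy two independent relations. Choose a disk $\Delta$ as in Theorem \ref{SL} that avoids this finite set, and a point $t_0\in\Delta$.

There is $\gamma_0\in\LL\otimes\R$ with $\partial\gamma_0=(P_1)-(0)$ and $u_{\gamma_0}(t_0)=0$. By Manin's theorem, $u_{\gamma_0}$ is not identically zero. By Rouch\'e's theorem, $u_\gamma$ has a zero $t_\gamma\in\Delta$ for all $\gamma$ in an open cone about $\gamma_0$, on which we may assume $n_1>0$. This cone contains $\gg Q^{\rho+2}$ primitive lattice vectors of length $\le Q$.

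The corresponding points $t_\gamma$ are distinct. For if $t_\gamma=t_{\gamma'}$, then $\partial\gamma$ and $\partial\gamma'$ are proportional, by the choice of $\Delta$. A non-trivial integer combination of $\gamma$ and $\gamma'$ is then a cycle with period zero, hence is zero. This forces $\gamma=\gamma'$.

These points have bounded height. Their degree over $F$ is at most the intersection number of $P_\gamma$ with the zero section, which is $O(Q^2)$ because the canonical height is quadratic.

Let $z_1,\dots,z_e$ consist of a $\Q$-basis of $\Lambda$, together with rational Betti lifts to $\M$ of the images under $\pi$ of a basis of $\LL$. So $e=\rho+s+2$. Let $y_\gamma$ be the flat section whose value at $t_\gamma$ is the image of $\xi_F$, where $\xi=\xi_{\gamma,t_\gamma}$ is the cycle \eqref{cycle}. This value is defined over $F(t_\gamma)$. By \eqref{reg} it differs from a rational lift of $\pi(\gamma)$ by an element of $\Lambda$. Hence $y_\gamma$ is a \emph{rational} combination of the $z_j$.

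By Lemma \ref{mono}, $\trdeg y_\gamma\ge5$. Theorem \ref{SL}(b) now gives
\begin{equation}\label{final}
Q^{\rho+2}\ \ll\ Q^2\cdot Q^{4(\rho+s+3)/5}.
\end{equation}
Letting $Q\to\infty$, we find $\rho\le4s+12$. By Proposition \ref{sections}, $\rho$ can be arbitrarily large. This contradiction proves Theorem \ref{low}. \qed

\section{The transcendental regulator along an isogeny class}

\subsection{Three families}

Let $S$ be the coarse moduli curve of elliptic curves, or of abelian surfaces with an action of a maximal order in an indefinite quaternion algebra over $\Q$, possibly split. Write $A_t$ for the abelian variety at $t$. By a \emph{cover} we mean a curve $B$ over $\Qb$ carrying a non-isotrivial family of such objects. We treat three cases together.
\begin{enumerate}
\item[(I)] $Y_t=A_t$ is an abelian surface, and $\V_t\subset H^2(A_t,\Q(2))$ is the orthogonal complement of the three generic divisor classes.
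\item[(II)] $Y_t=E_0\times A_t$ with $E_0$ and $A_t$ elliptic, and $\V_t=H^1(E_0)\otimes H^1(A_t)(2)$.
\item[(III)] $Y_t=X\times A_t$ with $X$ a $K3$ surface and $A_t$ elliptic, and $\V_t=T\otimes H^1(A_t)(2)$.
\end{enumerate}

On any cover, $\V$ is an irreducible polarizable variation of Hodge structure without invariant vectors. The holomorphic volume form of $Y_t$ is a functional $\omega_t$ on $\V_t$. It kills $F^0$ and the complementary summand of the cohomology. Over the upper half plane it can be normalized so that its periods span the polynomials in $\tau$ of degree $\le w$, where $w=2$ in case (I) and $w=1$ otherwise. Write $\Phi$ for $\Phi_{2,1}$ or $\Phi_{2,0}$, as appropriate.

\begin{prop}\label{hecke}
In each case, $\Phi$ has infinite rank on $Y_{t_0}$ for every $t_0\in S(\Qb)$.
\end{prop}

Case (III) gives Theorem \ref{three}. A $K3$ surface with $\ell\ge19$ has a Shioda--Inose structure \cite[Corollary 6.4]{Mo}. It thus maps rationally onto the Kummer surface of an abelian surface of Picard rank $\ge3$, and the latter is isogenous to a fiber in case (I). For an $H\oplus E_8\oplus E_8$-polarized surface, the corresponding abelian surface is a product of elliptic curves \cite{CD}, as in case (II). These constructions are defined over $\Qb$. By \S\ref{ext}, Proposition \ref{hecke} therefore implies Theorem \ref{high}.

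\subsection{A supply of normal functions}

By \S\ref{ext}, families of cycles $\xi_1,\dots,\xi_r$ over a cover give an extension
\[
0\to\V\to\EE\to\Q(0)^r\to0 .
\]
Its components $\nu_1,\dots,\nu_r$ are the normal functions of the cycles. Only normal functions arising in this way are considered below.

\begin{lemma}\label{unip}
If $\nu_1,\dots,\nu_r$ are independent over the division algebra $\End(\V)$, then the algebraic monodromy group of $\EE$ contains $\Hom(\Q^r,\V)=\V^r$.
\end{lemma}

\begin{proof}
Let $\mathfrak u$ be the intersection of this group with $\V^r$. The connected monodromy group is normal in the generic Mumford--Tate group \cite[Theorem 1]{A2}, so $\mathfrak u$ is a subvariation. If it is proper, a non-zero morphism $(\alpha_j):\V^r\to\V$ kills it. The extension $\sum\alpha_j\nu_j$ then has reductive monodromy, so its invariants form a line mapping onto $\Q(0)$. By the theorem of the fixed part \cite{SZ}, this line splits the extension. This contradicts independence.
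\end{proof}

\begin{lemma}\label{many}
As the cover varies, the rank of the space of normal functions is unbounded.
\end{lemma}

\begin{proof}
We first find one non-zero normal function. Chen and Lewis \cite[Theorem 1.1]{CL} show that real regulators span $H^{1,1}_\R$ for all abelian surfaces in a non-empty open subset of moduli. This property is invariant under isogeny, and isogeny classes are dense. In cases (I) and (II) it therefore holds for $Y_t$ with $t\in S(\C)$ transcendental. So some complex cycle has non-zero real regulator in $\V_t$. Spread it out over a $\Qb$-variety dominating $S$. The real regulator is continuous, so it remains non-zero on a suitable curve over $\Qb$ dominating $S$.

In case (III), take $f:\E\to X$ as in \S4. Let $\xi_t$ be the graph of $f|_{E_t}$ in $X\times E_t$, minus its image under $1\times[-1]$. This is homologically trivial, since $X$ has no odd cohomology. The class of its normal function in $H^1(B,\V)$ is the Leray component of the class of the total cycle. As a map on $T$ it is $\eta\mapsto2f^*\eta$, which is non-zero by \eqref{inj}.

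Now suppose the rank is bounded, and choose $B$ on which it is maximal. Identify a disk in $B$ with a disk in the upper half plane. Let $\mathcal S$ be the complex span of the functions
\[
\phi(\tau)=\langle\xi_F-\xi_B,\ \omega_\tau\rangle,
\]
for all families $\xi$ over $B$ and all flat lifts $\xi_B$. It is finite dimensional.

Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be close to the identity and rational for the $\Q$-form of $SL_2$ defining $S$. The isogeny between $A_\tau$ and $A_{g\tau}$ is algebraic over a correspondence $B\leftarrow B'\to B$ defined over $\Qb$. Transport cycles along it, and use the maximality of $B$. We find that $(c\tau+d)^w\phi(g\tau)$ agrees with an element of $\mathcal S$ on a smaller disk.

Such $g$ are dense near the identity of $SL_2(\R)$. So $\mathcal S$ is an $\mathfrak{sl}_2$-module, and the operators $\partial_\tau$ and $\tau^2\partial_\tau-w\tau$ act nilpotently on it. It follows that $\mathcal S$ consists of polynomials of degree $\le w$.

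For a non-zero normal function, we can therefore choose a complex flat lift $\xi_B$ with $\phi=0$. Extend an algebraic generator of $\C\omega_t$ to an algebraic section $\tilde\omega$ of $\EE^\vee$ killing $F^0$. Then $\tilde\omega$ kills $\xi_B$, and hence its whole monodromy orbit. By Lemma \ref{unip} the closure of that orbit is $\xi_B+\V_\C$. But $\tilde\omega$ is non-zero on $\V$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{hecke}}

Fix $\omega_{t_0}$, and suppose that $\Phi$ has finite rank on $Y_{t_0}$. Then the values of $\Phi$ on $\omega_{t_0}$, together with the periods, span a $\Q$-subspace $\Lambda\subset\C$ of finite dimension $s$.

Let $r$ be large. By Lemma \ref{many}, some cover $B/F$ carries families $\xi_1,\dots,\xi_r$ to which Lemma \ref{unip} applies. Put $\M=\EE^\vee$. Choose $\Delta$ as in Theorem \ref{SL}, and rational flat lifts $\xi_{j,B}$ over $\Delta$. Let $G$ be the space of flat sections of $\M$ that kill these lifts. Its dimension is $e=\rk\V$, which does not depend on $r$. By Lemma \ref{unip} and \eqref{orbit}, every non-zero $y\in G$ has $\trdeg y\ge r$.

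Let $t\in\Delta$ be such that $A_t$ is isogenous to $A_{t_0}$, and let $\psi:Y_t\to Y_{t_0}$ be the induced map. There is a unique $y\in G$ whose value at $t$ restricts to $\psi^*\omega_{t_0}$ on $\V_t$. By \eqref{reg},
\[
\langle y(t),\xi_{j,F}\rangle=\langle\psi^*\omega_{t_0},\ \xi_{j,F}-\xi_{j,B}\rangle
\]
represents $\pm\Phi(\psi_*\xi_{j,t})$, so it lies in $\Lambda$.

The lifts $\xi_{j,F}$ give a splitting $\M_t=\V_t^\vee\oplus\C^r$ defined over $F(t)$. In it, $y(t)$ lies in $\C\omega_t\oplus\Lambda^r$. The line $\C\omega_t$ is defined over $F(t)$, and any vector of $\Lambda^r$ is a complex combination of $s$ rational vectors. So the hypothesis of Theorem \ref{SL}(a) holds with $k=s+1$.

It remains to count such points $t$. Consider the large primes $p\le Q$. If $t_0$ is a CM point, keep only those inert in the CM field. The Hecke image $T_p(t_0)$ has $p+1$ points, counted with multiplicity. A coincidence between a point of $T_p(t_0)$ and one of $T_{p'}(t_0)$ gives an element of norm $pp'$ in the endomorphism order of $t_0$. So the multiplicities are bounded, and different primes give disjoint sets.

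The sets $T_p(t_0)$ equidistribute in $S(\C)$ \cite{COU}. Hence $\Delta$ contains $\gg Q^2/\log Q$ points lying over them. These points have degree $O(Q)$. They have height $O(\log Q)$, by the isogeny estimate for the Faltings height and its comparison with Weil heights \cite{Fa}. For $r$ large in terms of $e$ and $s$, Theorem \ref{SL}(a) with $c=r$ bounds their number by $O(Q^{3/2})$. This is a contradiction. \qed

\section{Remaining irrationality problems}

Theorem \ref{high} gives a positive answer to the question in \cite{CDKL} of whether a $K3$ surface of Picard rank $20$ carries cycles with non-trivial $\Phi_{2,1}$. But our proofs count cycles and never single one out. In particular, they do not decide the irrationality of the number $\kappa$ in \cite[\S7]{CDKL}, or of Harris's invariant.

We also fall short of proving that $\Phi_{2,1}$ itself has infinite rank on every $K3$ surface over $\Qb$. In \eqref{final} the coefficient of $\rho$ on the right is $4/(\dim U+2)$, and it must be less than $1$. This is why Theorem \ref{low} needs two classes beyond the holomorphic form. Finally, the product formula confines the method to surfaces over $\Qb$. It says nothing about a prescribed transcendental point of moduli.

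\begin{thebibliography}{CDKL}
\bibitem[A1]{A1} Y. Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.
\bibitem[A2]{A2} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[BBU]{BBU} G. Baldi, G. Binyamini, D. Urbanik, \emph{Algebraic Hodge generic points are dense}, arXiv:2606.08882.
\bibitem[BC]{BC} F. Barroero, L. Capuano, \emph{Linear relations in families of powers of elliptic curves}, Algebra Number Theory 10 (2016).
\bibitem[Bl]{Bl} S. Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. reine angew. Math. 350 (1984).
\bibitem[CDKL]{CDKL} X. Chen, C. Doran, M. Kerr, J. D. Lewis, \emph{Normal functions, Picard--Fuchs equations, and elliptic fibrations on K3 surfaces}, arXiv:1108.2223.
\bibitem[CG]{CG} X. Chen, F. Gounelas, \emph{Curves of maximal moduli on K3 surfaces}, arXiv:2007.01735.
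\bibitem[CL]{CL} X. Chen, J. D. Lewis, \emph{The Hodge-$\mathcal D$-conjecture for K3 and Abelian surfaces}, J. Algebraic Geom. 14 (2005); arXiv:math/0212314.
\bibitem[CD]{CD} A. Clingher, C. Doran, \emph{Modular invariants for lattice polarized K3 surfaces}, Michigan Math. J. 55 (2007).
\bibitem[COU]{COU} L. Clozel, H. Oh, E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).
\bibitem[Fa]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[FW]{FW} G. Faltings, G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994).
\bibitem[Ga]{Ga} C. Gasbarri, \emph{Analytic subvarieties with many rational points}, arXiv:0811.3195.
\bibitem[Ha]{Ha} B. Harris, \emph{Homological versus algebraic equivalence in a Jacobian}, Proc. Nat. Acad. Sci. USA 80 (1983).
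\bibitem[He]{He} M. Herblot, \emph{Algebraic points on meromorphic curves}, arXiv:1204.6336.
\bibitem[Hu]{Hu} D. Huybrechts, \emph{Curves and cycles on K3 surfaces}, with an appendix by C. Voisin, Algebr. Geom. 1 (2014).
\bibitem[Ja]{Ja} U. Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, 1990.
\bibitem[KLM]{KLM} M. Kerr, J. D. Lewis, S. M\"uller-Stach, \emph{The Abel--Jacobi map for higher Chow groups}, Compositio Math. 142 (2006).
\bibitem[La]{La} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991).
\bibitem[Li]{Li} D. Lilienfeldt, \emph{Heegner cycles in Griffiths groups of Kuga--Sato varieties}, arXiv:2107.06731.
\bibitem[Ma]{Ma} Yu. Manin, \emph{Rational points on algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).
\bibitem[Mi]{Mi} S. Mildenhall, \emph{Cycles in a product of elliptic curves, and a group analogous to the class group}, Duke Math. J. 67 (1992).
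\bibitem[MM]{MM} S. Mori, S. Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, Lecture Notes in Math. 1016, 1983.
\bibitem[Mo]{Mo} D. Morrison, \emph{On K3 surfaces with large Picard number}, Invent. Math. 75 (1984).
\bibitem[NS]{NS} Y. Nemoto, K. Sato, \emph{Construction of higher Chow cycles on cyclic coverings of $\mathbb P^1\times\mathbb P^1$, Part II}, arXiv:2603.04888.
\bibitem[No]{No} M. Nori, \emph{Cycles on the generic abelian threefold}, Proc. Indian Acad. Sci. Math. Sci. 99 (1989).
\bibitem[OAI]{OAI} OpenAI, \emph{Monodromy and algebraic relations among periods}, preprint, December 2026, as cited in arXiv:2612.21001.
\bibitem[Sc]{Sc} C. Schoen, \emph{Complex multiplication cycles on elliptic modular threefolds}, Duke Math. J. 53 (1986).
\bibitem[Si]{Si} J. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. reine angew. Math. 342 (1983).
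\bibitem[SZ]{SZ} J. Steenbrink, S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985).
\end{thebibliography}
\end{document}
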